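\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Unbounded solutions of the defocusing NLS equation]{Unbounded solutions of the defocusing cubic Schr\"odinger equation generated by four plane waves}
\author{Claude}
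\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation on the line, with a sum of four or more plane waves as initial datum. For almost every choice of amplitudes, however small, and for generic wave numbers, we show that the solution is global and that its values at each point of space are dense in $\C$. In particular, it is neither bounded nor almost periodic in time. We also determine its limit set under locally uniform convergence: it consists of all continuous functions whose Dirac spectrum is contained in that of the datum. The key ingredient is a relation between the density of states and the Schur function, which yields periodic approximants with very thin spectra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Imagine sending a few weak monochromatic waves through a medium with a repulsive self-interaction, such as an optical fiber with normal dispersion. The standard model is the defocusing cubic nonlinear Schr\"odinger (NLS) equation
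\begin{equation}\label{eq:nls}
iu_t=-u_{xx}+2|u|^2u,\qquad x,t\in\R .
\end{equation}
A single wave keeps its modulus forever. If there are several waves with commensurate wave numbers, the solution is periodic in space. Conservation of mass and energy then keeps it bounded, and integrability makes it almost periodic in time \cite{GK}. If the wave numbers are incommensurate, the line carries infinite mass and energy, and there is no period cell to stop these from accumulating in one place. Two questions arise.
\begin{enumerate}
\item Does a solution of \eqref{eq:nls} with smooth almost periodic data remain bounded?
\item Is it almost periodic in time? If it is not, what replaces the invariant torus of the periodic theory?
\end{enumerate}
The first belongs to the study of growth for nondecaying data taken up by Dodson, Soffer, and Spencer \cite{DSS}. The second is the NLS version of a conjecture made by Deift for the Korteweg--de Vries (KdV) equation \cite{Deift}.

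The positive results concern data whose Lax operator has thick spectrum. For KdV, see \cite{BDGL}. For \eqref{eq:nls}, Fillman, Li, Luki\'c, and Zhou \cite{FLLZ} proved almost periodicity in space and time for small analytic quasi-periodic data with Diophantine frequencies; see also \cite{BE,Zhang}. Without arithmetic conditions, local existence was proved by Oh \cite{Oh} and global existence recently by Klaus \cite{Klaus}.

In the negative direction, a program toward a smooth KdV counterexample was proposed in \cite{DLVY}. Chapouto, Killip, and Vi\c san \cite{CKV} found continuous almost periodic data whose KdV evolution is bounded but becomes discontinuous. The closest earlier work that we know is the recent preprint \cite{LP}, which constructs smooth limit-periodic data for which the solution of \eqref{eq:nls} is not almost periodic in time. To our knowledge, the first question has remained open for \eqref{eq:nls}, and so has the second for analytic quasi-periodic data.

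We show that boundedness, and hence almost periodicity, fails already for arbitrarily small trigonometric polynomials with four terms. We also identify what replaces the torus for these data. The spectrum of the Lax operator is conserved, so any limit of $u(\cdot,t)$ has its spectrum inside that of $u(\cdot,0)$. We prove that there is no other constraint.

Our starting point is the method of Fillman and Ong \cite{FO}. They bound the density of states (DOS) of a periodic CMV matrix from below in terms of its Schur functions, and conclude that growth of the transfer matrices on one part of a period makes the bands exponentially thin. This scheme originates with Avila \cite{A09}, and has continuum versions for Schr\"odinger \cite{DFL} and Dirac operators \cite{EFGL}. In those papers thin spectrum is the conclusion. Here it is a tool for the nonlinear flow: when the bands are thin enough, the isospectral torus of a periodic potential comes close to every function compatible with its gaps.

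There is one substantial obstacle to applying the method. The constructions just cited concatenate freely chosen perturbations, while we may vary only finitely many wave numbers. We replace concatenation by the slow drift of phases near a rational vector. Slow deformations of periodic potentials were used for a different purpose in \cite{A15}.

\section{Results}\label{sec:results}

\subsection{Unbounded Solutions}
Fix $d\ge4$. For $a\in\C^d$, $\alpha\in\R^d$, and $\theta\in\T^d=(\R/2\pi\Z)^d$, put
\[
V_{\alpha,\theta}(x)=\sum_{j=1}^d a_je^{i(\alpha_jx+\theta_j)},\qquad V_\alpha=V_{\alpha,0}.
\]
The solution of \eqref{eq:nls} with datum $V_\alpha$ is $u^\alpha(x,t)=U(\alpha x,t)$, where $U$ is the unique maximal smooth solution of
\begin{equation}\label{eq:torus}
iU_t=-(\alpha\cdot\nabla)^2U+2|U|^2U,\qquad U(\theta,0)=\sum_j a_je^{i\theta_j}.
\end{equation}
Thus $u^\alpha$ is smooth, and quasi-periodic in $x$, for as long as it exists.

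\begin{theorem}\label{t:dense}
For Lebesgue almost every $a\in\C^d$ there is a dense $G_\delta$ set $\mathcal G_a\subseteq\R^d$ with the following property. For $\alpha\in\mathcal G_a$, the solution $u^\alpha$ is global, and for every $x\in\R$ and $T>0$ both
\[
\{u^\alpha(x,t):t>T\}\quad\text{and}\quad\{u^\alpha(x,t):t<-T\}
\]
are dense in $\C$. In particular, $t\mapsto u^\alpha(x,t)$ is unbounded, and so not almost periodic, for every $x$.
\end{theorem}

For small $a$, the conclusion fails at the Diophantine vectors covered by \cite{FLLZ}, so ``generic'' cannot be replaced by ``rationally independent.'' It also fails for $d\le2$, where a Galilean transformation makes the datum periodic. We do not decide the case $d=3$, and we obtain no rate of growth.

\subsection{The Limit Set}
Let $C(\R)$ be the space of continuous complex-valued functions, not necessarily bounded, with the topology of locally uniform convergence. For $f\in C(\R)$, the Dirac operator
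\[
D_f=\begin{bmatrix} i\partial_x& f\\ \bar f&-i\partial_x\end{bmatrix}
\]
is essentially self-adjoint on $C_c^\infty(\R,\C^2)$. We write $\sigma(f)$ for its spectrum. Let $\Omega_\pm(\alpha)$ be the set of limits in $C(\R)$ of sequences $u^\alpha(\cdot,t_n)$ with $t_n\to\pm\infty$.

\begin{theorem}\label{t:omega}
The set $\mathcal G_a$ can be chosen so that, for every $\alpha\in\mathcal G_a$,
\[
\Omega_+(\alpha)=\Omega_-(\alpha)=\{f\in C(\R):\sigma(f)\subseteq\sigma(V_\alpha)\}.
\]
\end{theorem}

Section~\ref{sec:dirac} contains background on Dirac operators. In Section~\ref{sec:amp} we show that, for almost every $a$, rational wave numbers give nonresonant dynamics and open gaps. The DOS formula is proved in Section~\ref{sec:dos} and used in Section~\ref{sec:thin} to produce thin spectra. Section~\ref{sec:tori} describes the corresponding isospectral tori, and Section~\ref{sec:proofs} completes the proofs of both theorems. An inverse spectral statement is proved in Appendix~\ref{sec:app}.

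\section{Dirac Operators}\label{sec:dirac}

\subsection{Transfer Matrices and Schur Functions}
The equation $D_f\psi=z\psi$ reads
\begin{equation}\label{eq:x}
\psi'=\begin{bmatrix}-iz& if\\ -i\bar f& iz\end{bmatrix}\psi .
\end{equation}
For real $z$, its transfer matrices $T(y,x;z)$ belong to $\SU(1,1)$. For $z$ in the upper half-plane $\C_+$, let $\psi^\pm$ be the solutions that are square integrable at $\pm\infty$. The \emph{Schur functions} $s_+=\psi_1^+/\psi_2^+$ and $s_-=\psi_2^-/\psi_1^-$ take values in the unit disk, and $s_+(x,z)$ solves
\begin{equation}\label{eq:ric}
s'=-2izs+if+i\bar fs^2 .
\end{equation}
Convergence in $C(\R)$ implies strong resolvent convergence. Hence
\begin{equation}\label{eq:src}
f_n\to f\text{ in }C(\R),\ \lambda\in\sigma(f)\quad\Longrightarrow\quad\dist(\lambda,\sigma(f_n))\to0 .
\end{equation}

We say that a closed set $\Sigma\subseteq\R$ has \emph{rapidly shrinking gaps} if $\dist(\lambda,\Sigma)\le C_J(1+|\lambda|)^{-J}$ for all $J$ and all $\lambda\in\R$.

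\begin{lemma}\label{l:wkb}
Let $f$ and all its derivatives be bounded. Define $b_1=f$ and $b_{j+1}=ib_j'+\bar f\sum_{l=1}^{j-1}b_lb_{j-l}$. Then $s_+\sim\sum_jb_j(2z)^{-j}$ as $z\to i\infty$ along the imaginary axis, uniformly in $x$, and $\sigma(f)$ has rapidly shrinking gaps. All constants depend only on the bounds for $f$ and its derivatives.
\end{lemma}

\begin{proof}
The sum $s=\sum_{j\le J}b_j(2z)^{-j}$ solves \eqref{eq:ric} up to $O(|z|^{-J})$. For $z=iy$, the bounded function $e=s_+-s$ satisfies $e'=(2y+O(1))e+O(y^{-J})$, so $e=O(y^{-J-1})$. For large real $z=\lambda$, put
\[
\psi=(1-|s|^2)^{-1/2}\exp\Big(i\int_0^x(\lambda-\Re \bar fs)\Big)\begin{bmatrix}s\\1\end{bmatrix}.
\]
Since $\Re(\bar ss')=(1-|s|^2)\Im(\bar fs)+O(|\lambda|^{-J})$, we have $(D_f-\lambda)\psi=O(|\lambda|^{-J})$, while $1\le|\psi|\le2$. Long cutoffs of $\psi$ give the bound on $\dist(\lambda,\sigma(f))$.
\end{proof}

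Equation \eqref{eq:nls} is the compatibility condition between \eqref{eq:x}, with $f=u(\cdot,t)$, and
\begin{equation}\label{eq:t}
\psi_t=\begin{bmatrix}-i(2z^2+|u|^2)&2izu-u_x\\ -2iz\bar u-\bar u_x& i(2z^2+|u|^2)\end{bmatrix}\psi .
\end{equation}
For real $z$, this equation also has its propagator in $\SU(1,1)$.

We will use the following standard fact about rotation numbers (compare \cite{JM}). For a path in $\SU(1,1)$ starting at the identity, let $\Theta$ be the increment of the argument of its lower right entry. For any initial vector $\psi\neq0$ with $|\psi_1|\le|\psi_2|$, the increment of $\arg\psi_2$ differs from $\Theta$ by at most $\pi/2$. Thus $\Theta$ is additive under composition up to $\pi/2$. For a continuous cocycle over a flow on a compact space with invariant probability measure $\mathbb P$, it follows that
\begin{equation}\label{eq:quasi}
\Big|\lim_{t\to\infty}\frac1t\int\Theta_t\,d\mathbb P-\frac1T\int\Theta_T\,d\mathbb P\Big|\le\frac{\pi}{2T}\qquad(T>0).
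\end{equation}

\subsection{Periodic Potentials}
Let $V$ have period $L$. Its Floquet exponent
\begin{equation}\label{eq:k}
k(z)=z-\frac1L\int_0^L\overline{V(x)}\,s_+(x,z)\,dx
\end{equation}
satisfies $|k(z)-z|\le\|V\|_\infty$ and extends continuously to $\overline{\C_+}$, jointly in $z$ and $V$. The monodromy matrix has eigenvalues $e^{\pm ikL}$, and $\sigma(V)=\{\lambda\in\R:\Im k(\lambda)=0\}$. The \emph{rotation number} $\rho=\Re k$ is nondecreasing on $\R$, and $d\rho/\pi$ is the DOS. The set $\rho^{-1}(\pi n/L)=[\lambda_n^-,\lambda_n^+]$ is the gap with \emph{label} $\pi n/L$, taken with its endpoints. We denote its length by $\gamma_n$ and call it open if $\gamma_n>0$. The $\lambda_n^\pm$ are the periodic and antiperiodic eigenvalues, listed with multiplicity.

Let $\Iso(V)$ be the set of $L$-periodic potentials with the same numbers $\lambda_n^\pm$. It is invariant under translations and under multiplication by unimodular constants. We quote the following from \cite{GK}; for (c), see also \cite{GG}.

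\begin{theorem}\label{t:gk}
Let $\mathcal H=H^3(\R/L\Z,\C)$.
\begin{enumerate}
\item[(a)] The functions $\lambda_n^\pm$ are continuous on $\mathcal H$, the functions $\gamma_n^2$ are real analytic, and $\sum_n\gamma_n<\infty$.
\item[(b)] There is a real analytic diffeomorphism $V\mapsto(\zeta_n)_{n\in\Z}$ from $\mathcal H$ onto a weighted space $\ell^2(\Z,\C)$ such that $\zeta_n=0$ exactly when $\gamma_n=0$, and the isospectral sets are the tori on which every $|\zeta_n|$ is constant. The NLS flow is $\zeta_n(t)=e^{-i\omega_nt}\zeta_n(0)$. The frequencies $\omega_n$ are real analytic on $\mathcal H$ and constant on each torus.
\item[(c)] The problem on $[0,L]$ with $\psi_1=\psi_2$ at both ends has exactly one eigenvalue $\mu_n$ in each $[\lambda_n^-,\lambda_n^+]$, and no others. If $\mu_n$ is an interior point, its eigenfunction decays at exactly one of $\pm\infty$, which defines a sign $\epsilon_n$. Every choice of the points $\mu_n$ and signs $\epsilon_n$ is realized in $\Iso(V)$.
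\end{enumerate}
\end{theorem}

\section{Nonresonance and Open Gaps}\label{sec:amp}

Let $\mathcal Q$ be the set of vectors in $\Q^d$ with distinct entries. For $\alpha\in\mathcal Q$, let $L_\alpha$ be $2\pi$ times the least common denominator of the entries. It is a period of every $V_{\alpha,\theta}$.

We first treat the frequencies. As in the theory of finite-gap tori \cite{Kuksin}, we rule out an identical relation among them by passing to an explicitly solvable case.

\begin{lemma}\label{l:nonres}
Let $\alpha\in\mathcal Q$ and $L=L_\alpha$. For almost every $a\in\C^d$, the numbers $\omega_n(V_\alpha)$, $n\in\Z$, are rationally independent.
\end{lemma}

\begin{proof}
For $V\in\mathcal H$ and $\lambda\in\R$, let $q(\lambda,V)$ be the limit in \eqref{eq:quasi} for the cocycle \eqref{eq:t} at $x=0$, with $\mathbb P$ the Haar measure on $\Iso(V)$. By \eqref{eq:quasi} and Theorem~\ref{t:gk}(b), $q$ is jointly continuous.

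If $\gamma_n>0$, the eigenfunction at $\lambda_n^-$ is unique up to a factor and can be chosen with $\psi_1=\bar\psi_2$. Thus $\psi_1(0)/\psi_2(0)$ is a continuous map from $\{\gamma_n>0\}\subset\mathcal H$ to the circle. This set is homeomorphic to the product of $\C\setminus\{0\}$ and a Hilbert space. Therefore
\[
\psi_1(0)/\psi_2(0)=(\zeta_n/|\zeta_n|)^{\ell_n}e^{ib},
\]
with an integer $\ell_n$ and a continuous real function $b$, which is bounded on each torus. Equation \eqref{eq:t} transports the eigenfunction and preserves $\psi_1=\bar\psi_2$, so the increment of $\arg\psi_2$ up to time $t$ is $\ell_n\omega_nt/2+O(1)$. Hence
\begin{equation}\label{eq:qomega}
2q(\lambda_n^-(V),V)=\ell_n\omega_n(V).
\end{equation}
By density and continuity, \eqref{eq:qomega} also holds when $\gamma_n=0$.

Now take a single wave $u=Ae^{i\alpha_jx-i(\alpha_j^2+2A^2)t}$ with $A>0$. Put $y=\lambda+\alpha_j/2$. For $|y|\ge A$, let $\kappa=\operatorname{sgn}(y)\sqrt{y^2-A^2}$. Substitution shows that the line $\psi_1/\psi_2=(y-\kappa)u/A^2$, on which $|\psi_1|\le|\psi_2|$, is invariant under \eqref{eq:x} and \eqref{eq:t}. Only the gap $|y|<A$ is open, so the isospectral torus consists of the unimodular multiples of $u(\cdot,0)$. Computing the logarithmic derivatives of $\psi_2$, we get
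\[
\rho=\kappa-\tfrac12\alpha_j,\qquad q=\tfrac12\alpha_j^2+A^2-2\alpha_j\kappa+2|\kappa|\sqrt{\kappa^2+A^2}.
\]
At $\lambda_n^-$ we thus have $\kappa=\pi(n-n_j)/L$, where $n_j=-\alpha_jL/2\pi\in\Z$.

Suppose that $c$ is a finitely supported real sequence and that $\sum_nc_nq(\lambda_n^-,V_\alpha)=0$ for all $a$. The functions $1$, $A^2$, and $\sqrt{\kappa^2+A^2}$ for distinct $\kappa^2>0$ are linearly independent. Restricting $a$ to the $j$th axis gives $c_{n_j+l}+c_{n_j-l}=0$ for $l\ge1$, and $\sum_nc_n=0$. So $c$ is odd about $n_j$. Since it is odd about both $n_1$ and $n_2\ne n_1$, it is periodic, and hence zero.

By \eqref{eq:qomega}, the functions $a\mapsto\ell_n\omega_n(V_\alpha)$ are linearly independent. So no $\ell_n$ vanishes, and each nontrivial integer combination of the $\omega_n(V_\alpha)$ is a nonzero real analytic function of $a$. Each of these countably many functions vanishes on a null set.
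\end{proof}

Let $\Gamma_\alpha$ be the subgroup of $\R$ generated by the differences $\alpha_j-\alpha_1$.

\begin{lemma}\label{l:open}
Let $\alpha\in\mathcal Q$. For almost every $a$, all gaps of $V_\alpha$ with labels in $-\frac12\alpha_1+\frac12\Gamma_\alpha$ are open.
\end{lemma}

\begin{proof}
Write $V_\alpha=e^{i\alpha_1x}W$ and $\Gamma_\alpha=(2\pi/L_*)\Z$, so that $W$ has period $L_*$. A diagonal gauge transformation gives $\rho_{V_\alpha}(\lambda)=\rho_W(\lambda+\alpha_1/2)-\alpha_1/2$. By analyticity, it suffices to show that each gap of $W$, for the period $L_*$, is open for some $a$.

Take $a_2,\dots,a_d>0$ with $c:=i\sum_ja_j(\alpha_j-\alpha_1)\ne0$, and $a_1=-\sum_{j\ge2}a_j$. Then $W$ vanishes exactly on $L_*\Z$, and $W'(0)=c$. Multiply these amplitudes by $h^{-2}$. By scaling, the numbers $h\lambda_n^\pm(h^{-2}W)$ are the periodic and antiperiodic eigenvalues for $W_h(y)=h^{-1}W(hy)$ on $|y|\le L_*/2h$. On this interval $|W_h(y)|\ge c_0|y|$ and $|W_h'|\le C$, and $W_h(y)\to cy$ locally uniformly as $h\to0$. Squaring the operator, we see that a normalized eigenfunction with eigenvalue in $[-E,E]$ satisfies
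\[
\int|\psi'|^2+c_0^2y^2|\psi|^2\,dy\le E^2+C .
\]
Such eigenfunctions are precompact in $L^2(\R)$ as $h\to0$, and their limits are eigenfunctions of $D_{cy}$. The spectrum of $D_{cy}$ is discrete, simple, and unbounded in both directions.

Choose $E$ so that $\pm E$ are not eigenvalues of $D_{cy}$. For small $h$, it follows that no $h\lambda_n^\pm$ equals $\pm E$, and that those in $(-E,E)$ are simple. By continuity, the latter form a block of consecutive terms whose indices do not depend on $h$. Cutting off the eigenfunctions of $D_{cy}$ shows that each of its eigenvalues is a limit of such terms. So the block grows without bound at both ends as $E\to\infty$. Thus any given gap is open when $h$ is small.
\end{proof}

\emph{From now on we fix $a$ such that all $a_j\neq0$ and the conclusions of Lemmas~\ref{l:nonres} and \ref{l:open} hold for every $\alpha\in\mathcal Q$.} This excludes a null set.

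\section{A Formula for the DOS}\label{sec:dos}

The next result is the Dirac counterpart of the relation between the DOS and the Schur function in \cite[Sections~4 and 9]{FO}; see also \cite{EFGL}. We include the short proof.

\begin{prop}\label{p:dos}
Let $V$ have period $L\ge1$, and let $\lambda$ lie in the interior of a band. Then
\[
\rho'(\lambda)=\frac1L\int_0^L\frac{1+|s_+(x,\lambda)|^2}{1-|s_+(x,\lambda)|^2}\,dx\ \ge\ \frac cL\,\sup_{x,y\in\R}\|T(y,x;\lambda)\|,
\]
where $c>0$ depends only on a bound for $\|V\|_\infty$.
\end{prop}

\begin{proof}
Let $J=\operatorname{diag}(-1,1)$. Choose the Floquet solution $\psi$ with multiplier $e^{i\rho L}$ smoothly in $\lambda$, normalized by $\psi^*J\psi=1$. The integrand equals $|\psi|^2$. By \eqref{eq:x}, $(\psi^*J\partial_\lambda\psi)'=i|\psi|^2$. The increment of $\psi^*J\partial_\lambda\psi$ over a period is $iL\rho'$, which proves the identity. Next,
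\[
T(y,x;\lambda)=P(y)P(x)^{-1},\qquad P=\begin{bmatrix}\bar\psi_2&\psi_1\\ \bar\psi_1&\psi_2\end{bmatrix}\in\SU(1,1),
\]
so $\|T(y,x;\lambda)\|\le2\max|\psi|^2$. The function $|\psi|^2$ is periodic and its logarithmic derivative is bounded by $2\|V\|_\infty$. Hence its maximum is at most a constant times its integral over a period.
\end{proof}

\begin{lemma}\label{l:drift}
Let $\alpha\in\mathcal Q$ and $\theta\in\T^d$, and let $K$ be a compact interval disjoint from $\sigma(V_{\alpha,\theta})$. There is $c>0$ such that, if $\beta\in\mathcal Q$, $0<|\beta-\alpha|<c$, and $|\theta'-\theta|<c$, then
\[
\Leb\big(\sigma(V_{\beta,\theta'})\cap K\big)\le c^{-1}L_\beta\,e^{-c/|\beta-\alpha|}.
\]
\end{lemma}

\begin{proof}
For $\lambda\in K$, the monodromy matrix of $V_{\alpha,\theta}$ is hyperbolic. So all matrices sufficiently close to it preserve and expand a common cone, uniformly in $\lambda\in K$. If $c_1$ is small and $|\theta'-\theta|<c_1$, then $V_{\beta,\theta'}$ is uniformly close to $V_{\alpha,\theta}$ on $[0,c_1/|\beta-\alpha|]$. Dividing this interval into blocks of length $L_\alpha$, we find a transfer matrix of $V_{\beta,\theta'}$ with norm at least $c_2e^{c_2/|\beta-\alpha|}$. Now integrate Proposition~\ref{p:dos} over $\sigma(V_{\beta,\theta'})\cap K$. By \eqref{eq:k}, the increment of $\rho$ across $K$ is bounded independently of $\beta$ and $\theta'$.
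\end{proof}

\section{Sums of Plane Waves with Thin Spectra}\label{sec:thin}

We need slightly more than small measure. For a Borel set $A\subseteq\R$ and $R>0$, put
\[
\mathcal S_R(A)=\int_{-R}^R\min\Big\{1,\ \mathbf 1_A(p)+\int_{A\cap[-R,R]}\frac{d\lambda}{|\lambda-p|}\Big\}\,dp .
\]
This is monotone in $A$ and $R$, subadditive in $A$, and at least $\Leb(A\cap[-R,R])$. It vanishes on closed null sets. If $A$ is closed, the values of $\mathcal S_R$ on shrinking neighborhoods of $A$ converge to $\mathcal S_R(A)$, by dominated convergence. If $A$ consists of $n$ intervals of total length $\ell\le1$, we may treat separately the points within $\sqrt\ell$ of $A$ to get
\begin{equation}\label{eq:S}
\mathcal S_R(A)\le(1+2n+2R)\sqrt\ell .
\end{equation}

\begin{prop}\label{p:thin}
For all $R,\eps>0$, the set of $\beta\in\mathcal Q$ with $\mathcal S_R(\sigma(V_\beta))<\eps$ is dense in $\R^d$.
\end{prop}

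\begin{proof}
At most $CL_\beta$ bands of $V_{\beta,\theta'}$ meet $[-R,R]$. So, in the setting of Lemma~\ref{l:drift}, \eqref{eq:S} gives
\begin{equation}\label{eq:poly}
\mathcal S_R\big(\sigma(V_{\beta_N,\theta_N})\cap K\big)\to0
\end{equation}
whenever $0<|\beta_N-\alpha|\le C/N$, $L_{\beta_N}\le CN^d$, and $\theta_N\to\theta$.

Fix an open ball $B\subseteq\R^d$ in which all vectors have distinct entries. The real vectors $m$ with $\sum_jm_j=0$ for which $m\cdot\alpha$ takes both signs on $B$ form a nonempty relatively open cone. So we may choose a primitive $m\in\Z^d$ with
\[
\textstyle\sum_jm_j=0,\qquad m_4\ne0,\qquad m^\perp\cap B\ne\emptyset .
\]
Fix $\alpha\in\mathcal Q\cap m^\perp\cap B$. Let $\T_\varphi=\{\theta:m\cdot\theta=\varphi \bmod 2\pi\}$, and let $k_\varphi(z)$ be the average over $\theta\in\T_\varphi$ of the Floquet exponent of $V_{\alpha,\theta}$.

\begin{claim}\label{c:tilt}
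There are $\varphi_0,\varphi_1$ such that the real zeros of $\Phi=k_{\varphi_0}-k_{\varphi_1}$ form a closed null set.
\end{claim}

\begin{proof}[Proof of claim]
The function $\Phi$ is bounded and holomorphic in $\C_+$ and continuous up to $\R$. So it suffices to arrange $\Phi\not\equiv0$. By Lemma~\ref{l:wkb}, the coefficient of $(2z)^{-j}$ in the expansion of $z-k_\varphi$ is the average of $\bar Vb_j$ over $\T_\varphi$. This is a polynomial of degree at most $j+1$ in $V$, $\bar V$, and their derivatives. The averaging retains only the Fourier modes $e^{il\cdot\theta}$ with $l\in\Z m$.

Write $\sum_j|m_j|=2n$. Monomials of degree less than $2n$ contain no nonzero mode in $\Z m$. The part of $\bar Vb_{2n-1}$ of degree $2n$ is a positive multiple of $|V|^{2n}$. In it, the coefficient of $e^{im\cdot\theta}$ is a positive multiple of
\[
\prod_{m_j>0}a_j^{m_j}\prod_{m_j<0}\bar a_j^{\,-m_j}\ne0 .
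\]
So the coefficient of $(2z)^{1-2n}$ is a nonconstant function of $\varphi$.
\end{proof}

For $\beta\in\mathcal Q$, define the closed set $Z(\beta)=\bigcap_{\theta}\sigma(V_{\beta,\theta})$.

\begin{claim}
There is $\alpha'\in\mathcal Q\cap B$ with $\mathcal S_R(Z(\alpha'))<\eps$.
\end{claim}

\begin{proof}[Proof of claim]
Remove from $[-R,R]$ an open neighborhood of the zeros of $\Phi$ on which $\mathcal S_R<\eps/2$. At a remaining point $\lambda$, either $\Re\Phi(\lambda)\neq0$ or $\Im\Phi(\lambda)\ne0$. In the second case $\lambda\notin\sigma(V_{\alpha,\theta})$ for some $\theta$. So there is $\delta>0$ such that the remaining set is covered by finitely many compact intervals $K$, each of one of two types:
\begin{enumerate}
\item[(I)] $|\Re\Phi|\ge3\delta$ on $K$;
\item[(II)] $K\cap\sigma(V_{\alpha,\theta})=\emptyset$ for some $\theta$.
\end{enumerate}
Let $v_1,\dots,v_{d-1}\in\Z^d$ be a basis of $m^\perp$, and put $\beta_N=\alpha+\sum_iN^{-i}v_i$. For intervals of type (II), \eqref{eq:poly} gives $\mathcal S_R(Z(\beta_N)\cap K)\to0$. It remains to show that $Z(\beta_N)\cap K$ is finite for $K$ of type (I) and $N$ large.

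For each $l\in\Z^d\setminus\Z m$, we have $l\cdot\beta_N\ne0$ for large $N$. This has two consequences. First, the spacing of $\Gamma_{\beta_N}$ tends to zero. Otherwise, a fixed nontrivial integer relation between $\beta_{N,2}-\beta_{N,1}$ and $\beta_{N,3}-\beta_{N,1}$ would hold for infinitely many $N$, which is impossible because $m_4\ne0$.

Second, for fixed $\theta^i\in\T_{\varphi_i}$, $i=0,1$, the closed orbits $\theta^i+\R\beta_N$ equidistribute in $\T_{\varphi_i}$. Write $\rho_N(\lambda,\theta)$ for the rotation number of $V_{\beta_N,\theta}$. Apply \eqref{eq:quasi} to these orbits, and to the flow in direction $\alpha$ on $\T_{\varphi_i}$. It follows that $\rho_N(\cdot,\theta^i)\to\Re k_{\varphi_i}$ uniformly on $K$.

Thus, for large $N$ and each $\lambda\in K$, one of the labels in Lemma~\ref{l:open} lies between $\rho_N(\lambda,\theta^0)$ and $\rho_N(\lambda,\theta^1)$, at distance at least $\delta/2$ from both. Only finitely many labels are needed. Each corresponding gap is open at $\theta=0$, hence on a dense open set of $\theta$ by analyticity. After moving $\theta^0$ slightly, we may assume that all of them are open at $\theta^0$. Each then closes at only finitely many points of a segment from $\theta^0$ to $\theta^1$. Along this segment, the midpoint of the gap chosen for $\lambda$ passes from one side of $\lambda$ to the other, so it equals $\lambda$ somewhere. For all but finitely many $\lambda\in K$, the gap is open at that point, and so $\lambda\notin Z(\beta_N)$.
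\end{proof}

Finally, remove from $[-R,R]$ an open neighborhood of $Z(\alpha')$ on which $\mathcal S_R<\eps$. Cover the rest by finitely many compact intervals $K_i$, each disjoint from some $\sigma(V_{\alpha',\theta^{(i)}})$. Put $\beta_N=\alpha'+(N^{-1},\dots,N^{-d})$. The orbits $\R\beta_N$ equidistribute in $\T^d$, so they contain points converging to each $\theta^{(i)}$. The spectrum is constant along an orbit. Hence \eqref{eq:poly} gives $\mathcal S_R(\sigma(V_{\beta_N})\cap K_i)\to0$ for every $i$, and $\beta_N$ has the required property for large $N$.
\end{proof}

\section{Isospectral Tori of Thin Spectra}\label{sec:tori}

\subsection{Spectral Data}
For $f\in C(\R)$, define Herglotz functions
\[
m_\pm(z)=i\,\frac{1+s_\pm(0,z)}{1-s_\pm(0,z)},\qquad M=m_++m_- .
\]
Let $\nu_\pm$ be the measures in the Herglotz representations of $m_\pm$, and put
\[
\nu=\nu_++\nu_-,\qquad\tau=\nu_+-\nu_-,\qquad\eta(\lambda)=\tfrac1\pi\arg M(\lambda+i0)-\tfrac12 .
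\]
Then $|\tau|\le\nu$, $|\eta|\le\frac12$, and for a real constant $b$,
\begin{equation}\label{eq:exp}
\log\frac{M(z)}{2i}=b+\int\Big(\frac1{\lambda-z}-\frac{\lambda}{1+\lambda^2}\Big)\eta(\lambda)\,d\lambda .
\end{equation}
We write $\hat\tau(y)=\int e^{-2i\lambda y}\,d\tau(\lambda)$ in the sense of tempered distributions, and likewise $\hat\eta$. The following is proved in Appendix~\ref{sec:app}.

\begin{prop}\label{p:inv}
For $f\in C(\R)$, we have $M(z)\to2i$ as $\Im z\to\infty$. The distributions $\hat\eta$ and $\hat\tau$ are continuous functions, and
\begin{equation}\label{eq:trace}
f(0)=-\hat\eta(0)+\tfrac i2\hat\tau(0).
\end{equation}
If $f_n,f\in C(\R)$ and $(\hat\eta_{f_n},\hat\tau_{f_n})\to(\hat\eta_f,\hat\tau_f)$ in $C(\R)^2$, then $f_n\to f$ in $C(\R)$.
\end{prop}

We also use pairs $(\eta,\tau)$ that are not given by a potential. Call such a pair \emph{tame} if $\tau$ is a finite real measure of compact support, $|\eta|\le\frac12$, and $|\int_I\eta|\le Cr^{-2}$ for all $r\geq1$ and all bounded intervals $I\subseteq\{|\lambda|\ge r\}$. In that case $\hat\eta$ and
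\[
M(z)=2i\exp\int\frac{\eta(\lambda)}{\lambda-z}\,d\lambda
\]
are defined by improper integrals. We again write $\nu$ for the measure of the Herglotz function $M$. On an interval where $\eta$ is a step function with values $\pm\frac12$, the function $M$ is meromorphic, with poles at the upward jumps and zeros at the downward jumps.

\begin{defi}
Let $\Sigma$ have rapidly shrinking gaps. We call $\eta$ \emph{adapted} to $\Sigma$ if for each gap $(e,e')$ there is $\mu\in[e,e']$ such that $\eta=-\frac12$ on $(e,\mu)$ and $\eta=\frac12$ on $(\mu,e')$. The pair $(\eta,\tau)$ is adapted if, in addition, $|\tau|\le\nu$, with equality off $\Sigma$.
\end{defi}

If $\sigma(f)\subseteq\Sigma$, the pair of $f$ is adapted to $\Sigma$. Indeed, on a gap $m_\pm$ are real and meromorphic, and the Green function entries $-1/M$ and $m_+m_-/M$ are analytic. So $M$ has no zero there, hence at most one pole, and $m_\pm$ have no common pole.

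For periodic $g$, Floquet theory gives $m_-=-\bar m_+$ on the bands. Moreover, $M$ is a constant times $\sin(kL)$ divided by an entire function whose zeros are the $\mu_n$, all simple. Thus $\eta=0$ on $\sigma(g)$, the function $\eta$ is adapted to $\sigma(g)$ with the points $\mu_n$, and
\begin{equation}\label{eq:pertau}
\tau=\sum_{\lambda_n^-<\mu_n<\lambda_n^+}\epsilon_n\,\nu(\{\mu_n\})\,\delta_{\mu_n}.
\end{equation}
By Theorem~\ref{t:gk}(c), every pair of this form occurs in $\Iso(g)$.

\begin{theorem}\label{t:approx}
Let $V_N$ be smooth periodic potentials with spectra $\Sigma_N$, and let $\Sigma$ be closed. Assume that
\begin{enumerate}
\item[(i)] $\Sigma$ and the $\Sigma_N$ have rapidly shrinking gaps, with constants independent of $N$;
\item[(ii)] $\dist(\lambda,\Sigma_N)\to0$ for every $\lambda\in\Sigma$;
\item[(iii)] $\mathcal S_R(\Sigma_N)\to0$ for every $R$.
\end{enumerate}
If $f\in C(\R)$ and $\sigma(f)\subseteq\Sigma$, then every neighborhood of $f$ in $C(\R)$ meets $\Iso(V_N)$ for all large $N$.
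\end{theorem}

Approximating $\arg M$ by step functions, and then sharing $\nu$ between the two half-lines, is a technique of Poltoratski and Remling for Jacobi matrices \cite{PR}. Here the approximating spectra are prescribed, and uniform convergence requires control at high energy.

\subsection{Rounding}
We write $O(r^{-\infty})$ for a quantity that is $O(r^{-J})$ for every $J$.

\begin{lemma}\label{l:round}
Let $|\eta|\le\frac12$.
\begin{enumerate}
\item[(a)] Take disjoint intervals of length at most $\eps$ in a bounded set. One can replace $\eta$ on each of them by one of the constants $\pm\frac12$, so that the change $w$ satisfies $|\int_Iw|\le6\eps$ for every interval $I$. No change is made on those intervals where $\eta$ already equals one of these constants.
\item[(b)] Let $\Sigma$ have rapidly shrinking gaps, and let $r_\pm\in\Sigma$ with $\pm r_\pm\ge r$. One can replace $\eta$ by a constant $\pm\frac12$ on each gap outside $(r_-,r_+)$, so that the change $w$ satisfies $\int_Iw=O(\varrho^{-\infty})$ for intervals $I\subseteq\{|\lambda|\ge\varrho\}$, and
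\[
|\hat w(y)|\le\eps_r(1+|y|),\qquad\Big|\int\frac{w(\lambda)}{\lambda-z}\,d\lambda\Big|\le\frac{\eps_r}{\dist(z,\R\setminus(r_-,r_+))}.
\]
Here $0<\eps_r=O(r^{-\infty})$ depends only on $r$ and the gap bounds.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Set aside all but finitely many of the intervals, so that those set aside have total length at most $\eps$, and choose the nearer constant to the mean of $\eta$ on each of them. Treat the others from left to right. The two choices change the integral by amounts of opposite sign and of size at most $\eps$, so the running total can be kept in $[-\eps,\eps]$.

(b) Group the gaps according to the dyadic size of their distance from $0$, apply (a) to each group, and sum. The last two bounds follow by integration by parts.
\end{proof}

\begin{lemma}\label{l:tame}
Let $\Sigma$ have rapidly shrinking gaps, and let $(\eta,\tau)$ be the pair of some $f\in C(\R)$ with $\sigma(f)\subseteq\Sigma$. Then $(\hat\eta,\hat\tau)$ is a limit in $C(\R)^2$ of transforms of tame pairs adapted to $\Sigma$.
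\end{lemma}

\begin{proof}
Fix a smooth function $\chi$ with $\mathbf 1_{[-2,2]}\le\chi\le\mathbf 1_{[-3,3]}$, and put $\chi_r=\chi(\cdot/r)$. Multiplication by $\chi_r$ convolves the transforms with a Schwartz approximate identity. Since $\hat\eta$ and $\hat\tau$ are tempered and continuous, $\widehat{\chi_r\eta}\to\hat\eta$ and $\widehat{\chi_r\tau}\to\hat\tau$ in $C(\R)$. We also have
\begin{equation}\label{eq:norm}
\int\chi_R(\lambda)\frac{\lambda\,\eta(\lambda)}{1+\lambda^2}\,d\lambda\to b\qquad(R\to\infty).
\end{equation}
Indeed, by \eqref{eq:exp} the left side equals
\[
b-\log\frac{|M(iR)|}2+\int\Big(\frac t{1+t^2}-\frac{(1-\chi(t))\,t}{t^2+R^{-2}}\Big)\eta(Rt)\,dt .
\]
The kernel converges in $L^1$. Also $\eta(R\,\cdot)\to0$ weak$^*$, because its Poisson integral $\pi^{-1}\arg(M(Rz)/2i)$ tends to zero. This proves \eqref{eq:norm}.

Let $r$ be large and $\delta=r^{-3}$. Since $\nu([-4r,4r])\le Cr^2$, the pigeonhole principle gives points $r_\pm\in\Sigma$ with $r\le\pm r_\pm\le2r$ whose $10\delta$-neighborhoods have $\nu$-measure $O(r^{-2})$. For $R\ge r$, apply Lemma~\ref{l:round}(b) to $\chi_R\eta$. Call the result $\eta_1$, with associated $M_1$ and $\nu_1$. It is adapted to $\Sigma$ and satisfies the tameness bound. On $(r_-,r_+)$ we have $\eta_1=\eta$, so there $G=M_1/M$ is analytic and positive, and $\nu_1=G\nu$. By \eqref{eq:exp} and \eqref{eq:norm}, we can choose $R=R(r)$ so large that
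\begin{equation}\label{eq:G}
|G(z)-1|\le\frac{C\eps_r}{\dist(z,\R\setminus(r_-,r_+))}
\end{equation}
whenever $|z|\le5r$ and the distance is at least $\sqrt{\eps_r}$.

Let $0\le\phi\le1$ be supported in $[-4r,4r]$, with Lipschitz constant at most $1/\delta$. Its Poisson extension at height $h<1$ differs from $\phi$ by at most $r^C\sqrt h/(1+\lambda^2)$. Therefore
\[
\nu(\phi)=\frac1\pi\int\phi(\lambda)\Im M(\lambda+ih)\,d\lambda+O(r^C\sqrt h),
\]
and likewise for $\nu_1$, since $M_1(i)$ is bounded. Take $h=\eps_r^{1/4}$, and use \eqref{eq:G} together with $|M(\lambda+ih)|\le Cr^2/h$. We obtain, uniformly in $\phi$,
\begin{equation}\label{eq:test}
\nu_1(\phi)-\nu(\phi)=O(r^{-\infty}).
\end{equation}
In particular, the $5\delta$-neighborhoods of $r_\pm$ have $\nu_1$-measure $O(r^{-2})$.

Let $\phi_j(\lambda)=\max(0,1-|\lambda/\delta-j|)$, and put $t_j=\tau(\chi_r\phi_j)/\nu(\phi_j)\in[-1,1]$, with $0/0=0$. Define
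\[
\tau_1=G\tau\ \text{ on }(r_-,r_+),\qquad\tau_1=\Big(\sum_jt_j\phi_j\Big)\nu_1\ \text{ elsewhere}.
\]
The gaps outside $(r_-,r_+)$ carry no $\nu_1$-mass. So $(\eta_1,\tau_1)$ is tame and adapted, and $\hat\eta_1\to\hat\eta$ as $r\to\infty$.

It remains to compare $\hat\tau_1(y)$ with $\widehat{\chi_r\tau}(y)$. The parts within $2\delta$ of $r_\pm$ contribute $O(r^{-2})$. The rest of $(r_-,r_+)$ contributes $O(r^{-\infty})$, by \eqref{eq:G}. Outside this interval, only $O(r^4)$ indices $j$ have $\chi_r\phi_j\not\equiv0$, and each contributes at most
\[
|\nu_1(\phi_j)-\nu(\phi_j)|+2\delta|y|\big(\nu_1(\phi_j)+\nu(\phi_j)\big).
\]
By \eqref{eq:test}, these terms sum to $O((1+|y|)/r)$. Hence $\hat\tau_1\to\hat\tau$ in $C(\R)$.
\end{proof}

\subsection{Proof of the Approximation Theorem}

\begin{proof}[Proof of Theorem~\ref{t:approx}]
Let $(\eta,\tau)$ be a tame pair adapted to $\Sigma$. By Proposition~\ref{p:inv} and Lemma~\ref{l:tame}, it suffices to show that each neighborhood of $(\hat\eta,\hat\tau)$ contains $(\hat\eta_g,\hat\tau_g)$ for some $g\in\Iso(V_N)$, for all large $N$. Fix a compact interval $I$ whose interior contains the support of $\tau$ and whose endpoints are not atoms of $\nu$.

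\emph{Step 1: step functions that retain the atoms.}
We construct adapted functions $\eta_n$ and bounded open intervals $W_n\nearrow\R$ with endpoints in $\Sigma$ such that:
\begin{itemize}
\item $\eta_n$ is a step function with values $\pm\frac12$ on $W_n$, and $\eta_n=\eta$ off $W_n$;
\item $\hat\eta_n\to\hat\eta$ and $M_n\to M$ locally uniformly, so that $\nu_n\to\nu$ vaguely;
\item $\nu_n(\{e\})\to\nu(\{e\})$ for every atom $e$ of $\nu$.
\end{itemize}
Enumerate the atoms, and let $W_n$ contain $I$ and the first $n$ of them. We use
\begin{equation}\label{eq:atom}
\nu(\{e\})=\lim_{y\downarrow0}\,2y\exp\int\frac{(\lambda-e)\,\eta(\lambda)}{(\lambda-e)^2+y^2}\,d\lambda .
\end{equation}
We first arrange that $\eta=\frac12\operatorname{sgn}(\lambda-e)$ near each of these atoms $e$. If $e\notin\Sigma$, this already holds. If $e$ is an endpoint of a gap, it already holds on that gap, since otherwise \eqref{eq:atom} would vanish. On any other side of $e$, we redefine $\eta$ between $e$ and a nearby point of $\Sigma$. By \eqref{eq:atom}, the change near $e$ does not decrease the mass at $e$. If the intervals are short, the changes near the other atoms multiply that mass by a factor as close to $1$ as we wish.

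Next, cut $W_n$ at finitely many points of $\Sigma$ into gaps of $\Sigma$ and intervals of length at most $\eps$. Apply Lemma~\ref{l:round}(a) to the latter. This leaves a fixed neighborhood of each selected atom unchanged. So, as $\eps\to0$, the effect on its mass, on $\hat\eta$, and on $M$ tends to zero. We can thus achieve the first two properties together with $\liminf_n\nu_n(\{e\})\ge\nu(\{e\})$. Vague convergence gives $\limsup_n\nu_n(\{e\})\le\nu(\{e\})$.

On $W_n$, the measure $\nu_n$ is a finite sum of atoms at the upward jumps of $\eta_n$. Any such jump outside $\Sigma$ is a jump of $\eta$ in a gap, so it lies in the support of $\tau$. All downward jumps lie in $\Sigma$.

\emph{Step 2: signs.}
Partition $I$ into short intervals $I_l$ whose endpoints are not atoms of $\nu$. Take $\kappa>0$ small, and let $A$ be the finite set of atoms of $\nu$ in $I$ with mass at least $\kappa$. For $e\in A$, set
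\[
\tau_n(\{e\})=\frac{\tau(\{e\})}{\nu(\{e\})}\,\nu_n(\{e\}).
\]
By Step 1, the restrictions of $\nu_n$ to $\R\setminus A$ converge vaguely to that of $\nu$. So for large $n$, all other atoms of $\nu_n$ in $I$ have mass less than $\kappa$. Changing their signs one at a time, we can give those in $I_l$ signs so that their signed sum is within $2\kappa$ of $\tau(I_l\setminus A)$. This defines a measure $\tau_n$ on $I$. Its transform is arbitrarily close to $\hat\tau$ in $C(\R)$ if we take first the partition fine, then $\kappa$ small, and then $n$ large.

We have $|\tau_n|=\nu_n$ on $I$, except possibly at points $e\in A\cap\Sigma$. At such an exceptional point, reverse the sign of $\eta_n$ on $(e-\delta_1,e+\delta_2)$. This multiplies $M_n$ by
\[
\frac{(z-e)^2}{(z-e+\delta_1)(z-e-\delta_2)} .
\]
It creates a downward jump at $e\in\Sigma$ and splits the pole in two. As $\delta_1,\delta_2\to0$ with a fixed ratio, the mass $\nu_n(\{e\})$ is divided in the ratio $\delta_1:\delta_2$, and the other masses converge. Give the two poles opposite signs, and choose the ratio to reproduce $\tau_n(\{e\})$.

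Finally, replace $\eta_n$ by zero off $W=W_n$. Put $R=\dist(0,\partial W)$. By tameness, this changes the transform by $O((1+|y|)/R)$ and the masses in $I$ by factors $1+O(1/R)$.

We have now approximated $(\hat\eta,\hat\tau)$ as well as we like, with $R$ as large as we like, by the transforms of a pair $(\eta_*,\tau_*)$ of the following form. The function $\eta_*$ is a step function with values $\pm\frac12$ on $W$, and vanishes elsewhere. The measure $\tau_*$ equals $\sum_{p\in P}\epsilon_p\nu_*(\{p\})\delta_p$, where $P\subseteq I$ is a set of upward jumps and $\epsilon_p=\pm1$. All jumps not in $P$ lie in $\Sigma$, as do the endpoints of $W$. The mass $\nu_*(I)$ is bounded independently of these choices.

\emph{Step 3: passage to $\Sigma_N$.}
By (iii), for each $p\in P$ there are points $p_N\notin\Sigma_N$ with $p_N\to p$ and
\begin{equation}\label{eq:sparse}
\int_{\Sigma_N\cap W'}\frac{d\lambda}{|\lambda-p_N|}\to0,
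\end{equation}
where $W'$ is a fixed bounded neighborhood of $\overline W$. Move the jump at $p$ to $p_N$. Using (ii), move the other jumps and the endpoints of $W$ to nearby points of $\Sigma_N$. The resulting step functions converge to $\eta_*$ in $L^1$. By the explicit form of $M$ for a step function, their masses at $p_N$ converge to $\nu_*(\{p\})$.

Now set the function equal to zero on $\Sigma_N$. By \eqref{eq:sparse}, this changes it by $o(1)$ in $L^1$ and multiplies the mass at $p_N$ by $1+o(1)$. On the gaps of $\Sigma_N$ outside the displaced window, apply Lemma~\ref{l:round}(b). By (i), this changes the transform by $O((1+|y|)/R)$ and the masses at the $p_N$ by factors $1+O(1/R)$, uniformly in $N$.

The resulting function vanishes on $\Sigma_N$. It is adapted to $\Sigma_N$, because any two upward jumps in the window are separated by a downward jump at a point of $\Sigma_N$. Its only jumps inside gaps are the $p_N$. By Theorem~\ref{t:gk}(c) and \eqref{eq:pertau}, it equals $\eta_g$ for some $g\in\Iso(V_N)$ with $\tau_g=\sum_p\epsilon_p\nu_g(\{p_N\})\delta_{p_N}$. This $g$ gives the required approximation for all large $N$.
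\end{proof}

\section{Solutions with Generic Wave Numbers}\label{sec:proofs}

\begin{lemma}\label{l:lwp}
For $T>0$, let $\mathcal E_T$ be the set of $\alpha$ for which the solution of \eqref{eq:torus} exists on $[-T,T]$. Then $\mathcal E_T$ is open and contains $\Q^d$, and $\alpha\mapsto U$ is continuous from $\mathcal E_T$ to $C(\T^d\times[-T,T])$.
\end{lemma}

\begin{proof}
Fix an integer $s>d/2$. The operators $e^{it(\alpha\cdot\nabla)^2}$ are unitary on the algebra $H^s(\T^d)$ and strongly continuous in $(\alpha,t)$. Duhamel's formula gives local existence and uniqueness. Together with Gronwall's inequality, it also gives openness and continuity.

Since $\||U|^2U\|_{H^s}\le C_s\|U\|_\infty^2\|U\|_{H^s}$, the solution continues smoothly as long as it is bounded. If $\alpha\in\Q^d$, each $U(\theta+\alpha x,t)$ is a periodic solution of \eqref{eq:nls}. Conservation of mass and energy bounds it uniformly in $\theta$, $x$, and $t$.
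\end{proof}

Both proofs use the following approximants. Given any $\alpha\in\R^d$, Proposition~\ref{p:thin} provides $\beta_N\in\mathcal Q$ with $\beta_N\to\alpha$ and $\mathcal S_N(\sigma(V_{\beta_N}))<1/N$. By Lemma~\ref{l:wkb} and \eqref{eq:src}, the hypotheses of Theorem~\ref{t:approx} hold with $V_N=V_{\beta_N}$ and $\Sigma=\sigma(V_\alpha)$. By Lemma~\ref{l:nonres}, Theorem~\ref{t:gk}(b), and Kronecker's theorem,
\begin{equation}\label{eq:kron}
\{u^{\beta_N}(\cdot,t):\pm t>T\}\text{ is uniformly dense in }\Iso(V_{\beta_N})
\end{equation}
for every $T$ and either sign.

\begin{proof}[Proof of Theorem~\ref{t:dense}]
For $c\in\Q+i\Q$ and $n\ge1$, let $\mathcal O^\pm_{c,n}$ be the set of $\alpha$ with the following property: for every $x\in[-n,n]$ there is a time $t$ in the interval of existence such that $\pm t>n$ and $|u^\alpha(x,t)-c|<2/n$. This set is open, by Lemma~\ref{l:lwp} and compactness. To prove that it is dense, we show that it contains $\beta_N$ for large $N$.

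By (i), the gaps of $\Sigma_N$ longer than $1/n$ have total length bounded independently of $N$. By (iii), the total length of all gaps tends to infinity. If every $\mu_j$ is placed at an endpoint of its gap, then $\tau=0$, and \eqref{eq:trace} gives
\[
g(0)=\tfrac12\sum_j\pm\gamma_j ,
\]
where the signs may be chosen freely. Start with all signs negative and reverse those of the short gaps one at a time. For large $N$, this produces $g\in\Iso(V_{\beta_N})$ with $|g(0)-|c||\le1/n$. The torus is invariant under translations and unimodular factors, so \eqref{eq:kron} shows that $\beta_N\in\mathcal O^\pm_{c,n}$.

By the Baire category theorem, the intersection of all the sets $\mathcal E_n$ and $\mathcal O_{c,n}^\pm$ is a dense $G_\delta$ set. It has the stated property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:omega}]
The matrix in \eqref{eq:t} is bounded in $x$, uniformly on compact time intervals. So the evolution preserves polynomial boundedness of solutions of \eqref{eq:x}. By Schnol's theorem, $\sigma(u^\alpha(\cdot,t))$ is independent of $t$. Together with \eqref{eq:src}, this shows that every $f\in\Omega_\pm(\alpha)$ satisfies $\sigma(f)\subseteq\sigma(V_\alpha)$.

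For the converse, let $\mathcal U$ range over a countable base of $C(\R)$. Let $\mathcal O^\pm_{\mathcal U,n}$ be the set of $\alpha$ such that $u^\alpha(\cdot,t)\in\mathcal U$ for some $t$ in the interval of existence with $\pm t>n$. These sets are open, so their boundaries are closed and nowhere dense. Let $\mathcal G_a$ be the set from the previous proof with all these boundaries removed.

Let $\alpha\in\mathcal G_a$, $\sigma(f)\subseteq\sigma(V_\alpha)$, and $f\in\mathcal U$. By Theorem~\ref{t:approx} and \eqref{eq:kron}, we have $\beta_N\in\mathcal O^\pm_{\mathcal U,n}$ for large $N$. Thus $\alpha$ lies in the closure of this set. Since $\alpha$ is not on its boundary, $\alpha\in\mathcal O^\pm_{\mathcal U,n}$. This holds for every $n$ and every $\mathcal U\ni f$, so $f\in\Omega_\pm(\alpha)$.
\end{proof}

\appendix
\section{Recovering a Potential from Its Spectral Data}\label{sec:app}

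The argument follows Simon's $A$-function method \cite{Simon}, which was developed for Dirac systems in \cite{GS}.

\begin{proof}[Proof of Proposition~\ref{p:inv}]
Say that a holomorphic function $F$ on $\C_+$ has \emph{constant} $c$ and \emph{kernel} $K\in C[0,\infty)$ if, for every $\ell>0$,
\[
F(z)=c+\int_0^\ell K(y)e^{2izy}\,dy+O(e^{-2\ell\Im z})
\]
as $\Im z\to\infty$, uniformly in $\Re z$. If $h$ is holomorphic near $c$, then $h\circ F$ has such an expansion, with kernel $\sum_{j\ge1}h^{(j)}(c)K^{*j}/j!$. We have $|K^{*j}(y)|\le(\max_{[0,y]}|K|)^jy^{j-1}/(j-1)!$. So the series converges locally uniformly and depends continuously on $K$.

Suppose first that $|f|\le C$. Consider the equation
\begin{equation}\label{eq:A}
A(x,y)=-if(x+y)-i\int_0^y\bar f(x+t)\,(A*A)(x+t,y-t)\,dt,
\end{equation}
where the convolution is in the second variable. Its iteration series is dominated by $\sum_j4^jC^{2j+1}y^{2j}/(2j)!$, and so defines a continuous solution. For large $\Im z$, the function $\int_0^\infty A(x,y)e^{2izy}dy$ solves \eqref{eq:ric} and has modulus less than $1$. Two solutions of \eqref{eq:ric} on $[0,\ell]$ with values in the unit disk satisfy
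\[
|s(0)-\tilde s(0)|\le2\exp\Big(-2\ell\Im z+2\int_0^\ell|f|\Big),
\]
as one sees by subtracting the equations. So this integral equals $s_+$. The restriction of $A$ to $x+y\le\ell$ depends only on $f|_{[0,\ell]}$. The same estimate therefore shows, for arbitrary continuous $f$, that $s_+(0,\cdot)$ has constant $0$ and kernel $A(0,\cdot)$. This also applies to $s_-$, which is the function $s_+$ for the potential $\bar f(-x)$.

It follows that $\log(M/2i)$ and $m_+-m_-$ have constant $0$ and continuous kernels $K_1$ and $K_2$, with
\[
K_1(0)=-2i\Re f(0),\qquad K_2(0)=4i\Im f(0).
\]
Each of these two functions is the Fourier--Laplace transform of a tempered distribution on $[0,\infty)$. By the Paley--Wiener--Schwartz theorem, that distribution is the kernel. Taking imaginary parts of the boundary values, we find that $\hat\eta$ and $\hat\tau$ are the Hermitian extensions to $\R$ of $K_1/2i$ and $K_2/2i$. Their values at $0+$ are real, so both extensions are continuous, and \eqref{eq:trace} holds.

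Finally, convergence of $(\hat\eta,\hat\tau)$ gives locally uniform convergence of $K_1$ and $K_2$, hence of the kernels of $M$, of $m_\pm$, and of $s_\pm$. By \eqref{eq:A}, we have $f(x)=iA(x,0)$ and
\[
A(x,y)=A(0,x+y)+\int_0^x\overline{A(t,0)}\,(A*A)(t,x+y-t)\,dt .
\]
On a triangle $x+y\le\ell$, this is an evolution equation in $x$ whose nonlinearity is locally Lipschitz in the supremum norm. By Gronwall's inequality, uniform convergence of the data $A(0,\cdot)$ implies uniform convergence on the triangle. Thus $f_n\to f$ uniformly on $[0,\ell]$, and the same argument applies on $[-\ell,0]$.
\end{proof}

\end{document}
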